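# An optimal uniform bound in the geometric Bogomolov conjecture in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** The geometric Bogomolov conjecture asserts that small points are not dense on a non-special subvariety of an abelian variety over a function field. Yamaki proved it in dimension one and in codimension one, and Xie and Yuan proved it in general. Lin, Lu and Yap recently obtained a uniform version, with an inexplicit constant that depends on the degree of the subvariety.

In this paper we prove a bound in characteristic $p$ that is effective, uniform in the abelian variety, and optimal both in the degree of the equations and in the Faltings height. Let $X$ be a subvariety with stable Gauss map of a $g$-dimensional abelian variety $A$, not stabilized by a point of order $p$ and cut out by sections of $L$. Then the points of $X$ of $L$-height less than $c(g,p)h(A)$ lie on a divisor of class $m(g,p)L$ that does not contain $X$. When $A$ is simple, the same holds for every proper subvariety of positive dimension, after an isogeny that minimizes its normalized degree. Both results follow from a general theorem: the bound can fail only because of a finite subgroup scheme that is tangent to $X$ and lowers the Faltings height.

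## 1. Introduction

### 1.1. Effective forms of the Bogomolov conjecture

Let $K$ be the function field of a smooth projective curve over an algebraically closed field $k$ of characteristic $p>0$. Let $A$ be an abelian variety of dimension $g$ over $\overline K$, with stable Faltings height $h(A)$. For an even ample line bundle $L$ and a subvariety $X$, the *essential minimum* $\mu_L(X)$ is the infimum of the numbers $\epsilon$ for which the points of canonical height $\widehat h_L\le\epsilon$ are dense in $X$.

The geometric Bogomolov conjecture says that $\mu_L(X)>0$ unless $X$ is special. Gubler [Gu1] proved it for totally degenerate $A$, and Yamaki [Ya] for curves and divisors. The analogue in characteristic $0$ was settled in [GH] and [CGHX], and Xie and Yuan [XY] proved the conjecture in all characteristics.

As is pointed out in [Ya], the result there gives no explicit lower bound. For curves in their Jacobians, explicit bounds are due to Cinkir [Ci] and, in all characteristics, to Looper, Silverman and Wilms [LSW]; see also [Yu]. For general subvarieties, the closest result to ours is that of Lin, Lu and Yap [LLY, Theorem 1.2]. It bounds the height of a generating subvariety with finite stabilizer from below by $\epsilon(g,\deg X)\,h(B)$, where $B$ is isogenous to $A$. Their proof uses ultraproducts and gives no control of $\epsilon$.

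The effective Bogomolov problem of David and Philippon [DP] asks for the true dependence on $X$ and $A$. If $X$ is defined by equations of degree $\delta$, the expected order of $\mu_L(X)$ is at least $h(A)/\delta$. Over number fields, the expected dependence on the degree was obtained up to logarithms by Galateau [Ga], for a fixed $A$ with enough ordinary primes, and by Amoroso and Viada [AmV] for tori. We prove the bound $h(A)/\delta$ in characteristic $p$, with no logarithmic loss, and we identify the obstruction to it.

### 1.2. Small points on subvarieties of abelian varieties

We say that $L$ *cuts out* $X$ if $X$ is an irreducible component of the common zero locus of some sections of $L$. For $c>0$ and an integer $m\geq1$, we say that $X\subset A$ satisfies $\mathrm B(c,m)$ if the following holds.

> For every even ample $L$ that cuts out $X$ and every $P\in A(\overline K)$, the set
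> $$\{x\in X(\overline K)\mid \widehat h_L(x-P)<c\,h(A)\}$$
> lies on an effective divisor that is algebraically equivalent to $L^m$ and does not contain $X$.

This property implies
$$\mu_L(X)\ \geq\ c\,\frac{h(A)}{\delta}\qquad\text{whenever }L^\delta\text{ cuts out }X. \tag{1.1}$$

Put $d=\dim X$. We regard the tangent spaces of $X$ as subspaces of $\operatorname{Lie}A$. For a subspace $U\subset\operatorname{Lie}A$, let $t_X(U)$ be the dimension of $T_xX\cap U$ for general $x$. We call $X$ *spanning* if its tangent spaces at smooth points span $\operatorname{Lie}A$. We call it *stable* if
$$t_X(U)<\frac dg\dim U\qquad\text{for all }0\ne U\subsetneq\operatorname{Lie}A .$$
Every spanning curve is stable, and so is every divisor with trivial stabilizer scheme.

**Theorem 1.1** (§6.1). *There are effectively computable constants $c>0$ and $m$, depending only on $g$ and $p$, with the following property. Let $X\subset A$ be a subvariety with $0<d<g$ that is not stabilized by a point of order $p$. Assume that $X$ is stable, or that $A$ is ordinary and $X$ is spanning. Then $X$ satisfies $\mathrm B(c,m)$.*

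The constants do not depend on $K$, $A$, $X$ or the degree of $L$, and nothing is assumed about the reduction of $A$. The same constants $c,m$ serve in the next three statements.

**Corollary 1.2** (§6.1). *Let $g\geq2$, and let $X\subset A$ be a spanning curve that is not stabilized by a point of order $p$. Suppose that $L^\delta$ cuts out $X$. Then for every $P\in A(\overline K)$,*
$$\#\{x\in X(\overline K)\mid \widehat h_L(x-P)<c\,h(A)/\delta\}\le m\,\delta\deg_LX .$$

Without some hypothesis (1.1) is false, because isogenies of $p$-power degree change the Faltings height (§6.3). On a simple abelian variety such an isogeny also repairs the failure.

In what follows, a *$p$-subgroup* is a finite subgroup scheme $G$ whose order $|G|$ is a power of $p$. We write $X/G$ for the image of $X$ in $A/G$, and $e_X(G)$ for the degree of $X\to X/G$. Passing from $X$ to $X/G$ multiplies the normalized degree $\deg_LX/(\deg_LA)^{d/g}$ by $|G|^{d/g}/e_X(G)$.

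**Theorem 1.3** (§6.2). *Let $A$ be simple and let $X$ be any subvariety with $0<d<g$. Then $|G|^{d/g}/e_X(G)$ attains a minimum as $G$ runs over the $p$-subgroups. For one of the minimizing $G$, the subvariety $X/G\subset A/G$ satisfies $\mathrm B(c,m)$.*

If $A$ is not isogenous to a constant abelian variety, then $h(A/G)>0$. So Theorem 1.3 contains the geometric Bogomolov conjecture for such simple $A$. Its proof uses neither equidistribution nor the Manin–Mumford conjecture.

Both theorems come from the following result. Put
$$\sigma(X)=\min_{U\subsetneq\operatorname{Lie}A}\frac{d-t_X(U)}{g-\dim U}.$$
Then $\sigma(X)\le d/g$, and $\sigma(X)>0$ if and only if $X$ is spanning. We call a $p$-subgroup $G$ *tangent to $X$* if
$$e_X(G)/e_X(G')\geq[G:G']^{\sigma(X)}\qquad\text{for all subgroup schemes }G'\subset G .$$

**Theorem 1.4** (§5.2). *Let $X\subsetneq A$ be a spanning subvariety. Assume that $h(A/G)\geq\frac12h(A)$ for every $p$-subgroup $G$ tangent to $X$. Then $X$ satisfies $\mathrm B(c,m)$.*

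The results have limits. Our constants depend on $p$, whereas those of [LLY] do not. We treat only function fields of one variable. We prove the reduction by an isogeny in Theorem 1.3 only for simple $A$.

### 1.3. Idea

The first ingredient is a height inequality (Proposition 4.2). If $Y\subset A$ is cut out by $L$ and has a separable dominant rational map to an abelian variety $A'$, then
$$h(A')\le C(\dim A)\,\bigl(h(A)+\mu_L(Y)\bigr). \tag{1.2}$$
To prove it, we construct equations of $Y$ of small height. At a small point of $Y$, Hensel's lemma gives a $v$-adic disc in $Y$ for each place $v$, and the product formula bounds the product of the radii from below. The Schwarz lemma then bounds the differential of the map to $A'$.

The second ingredient is that Frobenius multiplies the Faltings height by $p$. Suppose that $X$ is a spanning curve with trivial stabilizer, and let $q=p^n$. Then $[q]X\subset A$ is birational to $X^{(q)}\subset A^{(q)}$. So a power of $[q]X$ maps separably onto $A^{(q)}$, and (1.2) gives
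$$q\,h(A)\le C\,h(A)+C(q)\,\mu_L(X).$$
A fixed $q>2C$ yields the result.

In higher dimension $[q]X$ need not be birational to a Frobenius twist of $X$. We therefore take a power $X^N$, change coordinates by an element of $\mathrm{SL}_N(\mathbb Z)$, and multiply only the last $N-M$ coordinates by $q$, with $M/N$ slightly below $\sigma(X)$. We show that the image maps separably onto a quotient of $A^{(q)}$ by a tangent subgroup. The hypothesis of Theorem 1.4 says that this quotient still has large height.

Playing a height inequality against Frobenius goes back to Szpiro [Sz], and the factorization of $[q]$ through Frobenius is used on subvarieties in [AbV]. Confining small points to a divisor of controlled degree is the point of view of [AmV]. Other borrowed arguments are credited where they occur.

### 1.4. Organization

Section 2 collects facts on norms, small sections and equations. Section 3 proves a statement on sums of general tangent spaces. Section 4 proves the height inequality, and §5 proves Theorem 1.4. In §6 we deduce the other results and show that (1.1) is optimal.

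## 2. Preliminary

### 2.1. Notation and convention

Subvarieties are closed and integral. We write $L^m$ for $L^{\otimes m}$, and $L^{\boxtimes N}$ for the product bundle on $A^N$. On an abelian variety, an ample line bundle has no higher cohomology, a product of two ample line bundles is base-point free, and the cube of an ample line bundle is very ample [Mu].

Let $A[F^n]$ be the kernel of the relative Frobenius $A\to A^{(p^n)}$. Then $X/A[F^n]=X^{(p^n)}$. Since $\overline K$ is perfect, twisting gives a bijection between the subgroup schemes of $A$ and those of $A^{(p^n)}$.

Let $\mathcal M$ be a line bundle on $A$ and $Y$ a subvariety. A subset $\Sigma\subset Y(\overline K)$ is *$\mathcal M$-dense* if every section in $H^0(A,\mathcal M)$ that vanishes on $\Sigma$ vanishes on $Y$. The following facts are immediate.

- If $\Sigma$ is $\mathcal M\otimes\mathcal M'$-dense and $s\in H^0(A,\mathcal M')$ is not zero on $Y$, then $\Sigma\setminus\operatorname{div}(s)$ is $\mathcal M$-dense.
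- If $\Sigma$ is $\mathcal M$-dense, then $\Sigma^N$ is $\mathcal M^{\boxtimes N}$-dense in $Y^N$.
- If $\psi$ is an isogeny and $\Sigma$ is $\psi^*\mathcal M$-dense, then $\psi(\Sigma)$ is $\mathcal M$-dense in $\psi(Y)$.

Sums over $v$ run over the places of a sufficiently large finite extension $K'/K$, with $\log|a|_v=-\operatorname{ord}_v(a)/[K':K]$. They do not change when $K'$ is enlarged. Let $\mathbb C_v$ be a completed algebraic closure of $K'_v$.

### 2.2. Norms and canonical heights

The semi-abelian model of $A$ gives a norm on $\operatorname{Lie}A$ at each $v$. For a subspace $U$ with basis $u_1,\dots,u_r$, put $\deg U=-\sum_v\log\|u_1\wedge\dots\wedge u_r\|_v$. By definition $h(A)=-\deg\operatorname{Lie}A$.

This height is non-negative, and it vanishes only for constant $A$. It is additive in products, and $h(A^{(p)})=p\,h(A)$. The dual abelian variety satisfies $h(A^\vee)=h(A)$. See [MB], and also [Su] for the last equality.

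An even line bundle $L$, once rigidified, has canonical metrics $\|\cdot\|_v$, and $\widehat h_L(x)=-\sum_v\log\|s(x)\|_v$ whenever $s(x)\ne0$. For $0\neq s\in H^0(A,L)$ put
$$H(s)=\sum_v\log\|s\|_{v,\sup},\qquad \|s\|_{v,\sup}=\sup_{x\in A(\mathbb C_v)}\|s(x)\|_v .$$

We use Raynaud's uniformization; see [Gu2, §4]. Over $\mathbb C_v$, the space $A^{\rm an}$ is the quotient of a group $E$ by a lattice, where $E$ is an extension of an abelian variety $B$ with good reduction by a torus. The pull-back of $L$ to $E$ comes from $B$. Its canonical metric is the model metric multiplied by a function of the valuation map of $E$.

Let $A^+$ be the residue class of the origin. It is an open unit polydisc whose coordinates induce the norm of $\operatorname{Lie}A$. By the description above, $L$ has an analytic frame of constant norm on each translate $x+A^+$. In this frame, Cauchy's estimate bounds the norms of the Taylor coefficients of $s$ at $x$ by $\|s\|_{v,\sup}$.

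The next lemma is the non-archimedean Schwarz lemma; compare [Be, §4.5] and [Che].

**Lemma 2.1.** *If $\gamma$ is an analytic map from the open disc of radius $\rho$ over $\mathbb C_v$ to $A^{\rm an}$, then $\|\gamma'(0)\|_v\le\rho^{-1}$.*

*Proof.* We may assume $\gamma(0)=0$. Restrict $\gamma$ to a smaller closed disc. This disc is simply connected, so $\gamma$ lifts to $E$. The composite map to $B$ extends to a semistable formal model of the disc. The special fiber of that model is a connected union of rational curves, so it maps to the origin of the reduction of $B$.

Over the residue class of the origin of $B$, the torus torsor is trivial. An invertible function $u$ on the disc with $u(0)=1$ satisfies $|u-1|<1$. Hence $\gamma$ takes values in $A^+$, and Cauchy's estimate applies. $\square$

### 2.3. Small sections

**Theorem 2.2** (Moret-Bailly, de Jong–Shokrieh). *Let $\Theta$ be an even line bundle defining a principal polarization of an abelian variety $Z$, and let $0\ne\vartheta\in H^0(Z,\Theta)$. Then $H(\vartheta)=\frac12h(Z)$.*

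This is the function field form of [dJS, Theorem A], which rests on the key formula of [MB]. There $\frac12h(Z)$ is written as a sum of two terms. The first is $\sum_v\int\log\|\vartheta\|_v$, taken for the canonical probability measures; it equals $\dim Z$ times the normalized height of the theta divisor. The second is the sum of the local invariants $\log\|\vartheta\|_{v,\sup}-\int\log\|\vartheta\|_v$.

**Proposition 2.3.** *For every even ample $L$, the space $H^0(A,L)$ is spanned by sections $s$ with $H(s)\le4h(A)$.*

*Proof.* Zarhin's trick [MB, Ch. IX] gives a principal polarization of $Z=A^4\times(A^\vee)^4$ whose restriction to the first factor $A$ is the polarization of $L$. With the notation of Theorem 2.2, we have $H(\vartheta)=4h(A)$.

Let $A^\perp$ be the kernel of $Z\cong Z^\vee\to A^\vee$. It is an abelian subvariety, and $A\cap A^\perp$ is the group scheme $K(L)$. The class of $L\otimes\Theta^{-1}|_A$ is $2$-torsion. So there is a torsion point $\tau\in Z$ such that the map
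$$A\times A^\perp\to Z,\qquad(x,y)\mapsto x+y+\tau$$
pulls $\Theta$ back to a bundle $L\boxtimes L'$. Write the pull-back of $\vartheta$ as $\sum_as_a\otimes s'_a$ with linearly independent $s'_a$, and let $S\ne0$ be the span of the $s_a$.

For every scheme-valued point $u$ of $K(L)$, translation by $(u,-u)$ lifts to an automorphism of $L\boxtimes L'$ that fixes this section. Hence $S$ is stable under the theta group scheme of $L$. That group scheme acts irreducibly on $H^0(A,L)$ in every characteristic ([Se, Appendix]; see also [MB, Ch. V]). So $S=H^0(A,L)$.

Torsion points are dense in $A^\perp$. Therefore $H^0(A,L)$ is spanned by restrictions to $A$ of torsion translates of $\vartheta$. Canonical metrics are compatible with restriction and with torsion translation, so the non-zero restrictions have height at most $H(\vartheta)$. $\square$

**Corollary 2.4.** *Every subspace $U\subset\operatorname{Lie}A$ satisfies $\deg U\le8h(A)\dim U$.*

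*Proof.* Take $L$ even and very ample, and a basis $s_0,s_1,\dots$ as in Proposition 2.3 with $s_0(0)\ne0$. The differentials $\omega_a$ of $s_a/s_0$ at $0$ span the dual of $\operatorname{Lie}A$. Cauchy's estimate gives
$$\|\omega_a\|_v\le\|s_a\|_{v,\sup}\,\|s_0\|_{v,\sup}\,\|s_0(0)\|_v^{-2},$$
so $\sum_v\log\|\omega_a\|_v\le8h(A)$. Choose $\dim U$ of the $\omega_a$ that are independent on $U$, and apply the product formula to their determinant on a basis of $U$. $\square$

### 2.4. Equations of subvarieties

**Lemma 2.5.** *Let $\pi:A\to A_1$ and $\pi':A_1\to A$ be isogenies with $\pi'\pi=[q]$. If an even ample $L$ cuts out $Y$, then $\pi'^*L^a$ cuts out $\pi(Y)$ for every $a\geq q^{2\dim A}+2$.*

*Proof.* Let $I_Y\subset H^0(A,L^q)$ be the space of sections vanishing on $Y$, and let $Z$ be its zero locus. Then $Y$ is a component of $Z$.

Let $b$ be a point of $\ker\pi$. Translation by $b$ preserves the class of $L^q$. So $I_{Y+b}$ has zero locus $Z+b$ and the same dimension as $I_Y$. If $Y\subset Z+b$, then $I_{Y+b}\subset I_Y$, and hence $Z+b=Z$. Thus $Y$ is a component of $\bigcup_b(Z+b)$, and $\pi(Y)$ is a component of $\pi(Z)$.

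The set $\pi(Z)$ is the common zero locus of the norms of the elements of $I_Y$. These norms are sections of $\mathcal N=\operatorname{Nm}_\pi(L^q)$. Since $L^{q^2}\cong\pi^*\pi'^*L$, we have $\mathcal N^q\cong\pi'^*L^{\deg\pi}$. As $\deg\pi\le q^{2\dim A}$, the bundle $\pi'^*L^a\otimes\mathcal N^{-1}$ is a product of two ample bundles. It is therefore base-point free, and the lemma follows. $\square$

The next lemma is a variant of the interpolation estimates of Chardin and Philippon [CP].

**Lemma 2.6.** *For each $n$ there is an integer $m_0=m_0(n)$ with the following property. Let $\dim A\le n$, and let $Y\subsetneq A$ be cut out by a very ample $L$. Let $I\subset H^0(A,L^{m_0})$ be the space of sections vanishing on $Y$, and let $\nu$ be its codimension. Let $(R,\mathfrak m)$ be the local ring of $A$ at the generic point of $Y$, and trivialize $L$ there. Then every non-zero $\overline K(Y)$-linear form $\xi$ on $\mathfrak m/\mathfrak m^2$ satisfies*
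$$\dim_{\overline K}\xi(I)\geq\nu/2 .$$
*In particular, every subspace of $I$ of codimension less than $\nu/2$ spans $\mathfrak m/\mathfrak m^2$.*

*Proof.* Let $e=\dim Y$, $r=\operatorname{codim}Y$ and $D=\deg_LY$. Choose sections $f_1,\dots,f_r$ of $L$ that generate an $\mathfrak m$-primary ideal. Choose sections $s_0,\dots,s_e$ with no common zero on $Y$, and use $s_0$ as the trivialization. Put $K_0=\overline K(t_1,\dots,t_e)$. Then $t_i\mapsto s_i/s_0$ makes $R$ a $K_0$-algebra, with $[R/\mathfrak m:K_0]=D$.

On $A\otimes K_0$, consider the Koszul complex $\mathcal K$ of the $\dim A$ sections $f_i^2$ and $s_i-t_is_0$. Their zero scheme contains $\operatorname{Spec}R/(f_1^2,\dots,f_r^2)$ as an isolated point, and they form a regular sequence there. So the structure sheaf of this point is a direct summand of $\mathcal K$ in the derived category.

Put $\ell=2n+1$. The terms of $\mathcal K\otimes L^\ell$ have no higher cohomology, so $H^0(A,L^\ell)\otimes K_0$ surjects onto $\mathbb H^0(\mathcal K\otimes L^\ell)$. Hence it surjects onto $R/(f_1^2,\dots,f_r^2)$.

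Let $J\subset\mathfrak m$ be the kernel of $\xi$. It contains $\mathfrak m^2$, and $R/J$ has dimension $2D$ over $K_0$. So there are $2D$ sections of $L^\ell$ that form a $K_0$-basis of $R/J$. Multiplying them by the monomials in $s_0,\dots,s_e$, we see that the image of $H^0(A,L^{m_0})$ in $R/J$ has dimension at least $2D\binom{m_0-\ell+e}{e}$ over $\overline K$.

Its image in $R/\mathfrak m$ has dimension $\nu\le h^0(Y,L^{m_0})\le D\binom{m_0+e}{e}$. The last bound follows by induction on $e$, using general hyperplane sections, which are reduced. It remains to choose $m_0$ with $\binom{m_0-\ell+e}{e}\geq\frac34\binom{m_0+e}{e}$ for all $e\le n$. $\square$

**Remark 2.7.** Let $\mathcal M$ be very ample, and let $f_1,\dots,f_r\in H^0(A,\mathcal M)$ vanish on $Y$ and form a basis of $\mathfrak m/\mathfrak m^2$. Take a section $s$ of $\mathcal M$ that is not zero on $Y$, and a basis $(\partial_a)$ of $\operatorname{Lie}A$. The entries of the matrix $\bigl(s^2\partial_a(f_i/s)\bigr)$ are global sections of $\mathcal M^2$. Some $r\times r$ minor $\Delta\in H^0(A,\mathcal M^{2r})$ is not zero on $Y$.

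At a point $y\in Y$ with $\Delta(y)\ne0$, the differentials $df_i$ are independent and $Y$ is smooth. Cramer's rule gives a basis of $T_yY$ whose coordinates are the values at $y$ of fixed sections of $\mathcal M^{2r}$.

## 3. Sums of general tangent spaces

The aim of this section is Proposition 3.2, which provides the change of coordinates described in §1.3.

Let $V$ be a $\overline K$-vector space of dimension at most $g$. Let $S$ be a variety and $T\subset V\otimes\mathcal O_S$ a subbundle of rank $d$. For $U\subset V$, let $t(U)$ be the generic dimension of $T_x\cap U$. For $x\in S^N$ and an $M\times N$ matrix $u=(u_{li})$, define
$$\lambda_{u,x}:\bigoplus_{i=1}^NT_{x_i}\to V^M,\qquad(w_i)\mapsto\Bigl(\sum_iu_{li}w_i\Bigr)_{1\le l\le M}.$$
The proof of the next lemma adapts the stationarity argument of Ådlandsvik [Åd] and of Blomenhofer and Casarotti [BC].

**Lemma 3.1.** *Let $\sigma>0$, and let $(u,x)$ be general.*

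1. *If $d-t(U)\geq\sigma\dim(V/U)$ for all $U$, and $N\geq M/\sigma+g+1$, then $\lambda_{u,x}$ is surjective.*
2. *If $t(U)\le\sigma\dim U$ for all $U$, and $(N+g)\sigma<M$, then $\lambda_{u,x}$ is injective.*

*Proof.* For $y=(x,b)\in S\times(\mathbb A^M\setminus0)$, put $E_y=T_x\otimes b\subset V\otimes\overline K^M$. Let $y_0,y_1,\dots$ be independent generic points, with values in a large field $\Omega$. For a finite set $I$ of positive integers, put $E_I=\sum_{i\in I}E_{y_i}$. The number $a_n=\dim(E_{y_0}\cap E_I)$ depends only on $n=\#I$. It is non-decreasing in $n$ and lies between $0$ and $d$. So among any $d+1$ consecutive positive integers there is an $n$ with $a_n=a_{n+1}$.

Fix such an $n$. The space $E_{y_0}\cap E_I$ does not change when one index is added to a set $I$ of size $n$. It is therefore the same for all such $I$, and it is contained in $E'=\bigcap_{\#I=n}E_I$.

Now consider the intersection of the spaces $E_{z_1}+\dots+E_{z_n}$ over all tuples of $\overline K$-points for which this sum has maximal dimension. It is stable under $\mathrm{GL}_M$, so it equals $U\otimes\overline K^M$ for some $U\subset V$. By density, its extension to $\Omega$ lies in $E'$. It is also the intersection of finitely many of these sums, so by semicontinuity it has dimension at least $\dim E'$. Hence $E'=U\otimes\Omega^M$, and $a_n=t(U)$.

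By symmetry, the images of $E_{y_0},\dots,E_{y_n}$ modulo $E'$ are in direct sum. Since $E'\subset E_I$ and $\dim E_I\le nd$, we obtain
$$(n+1)(d-t(U))\le M\dim(V/U),\qquad M\dim U\le n\,t(U).$$

For (1), take $n$ between $\lceil M/\sigma\rceil$ and $\lceil M/\sigma\rceil+d$. The first inequality forces $U=V$, so $E_I$ is the whole space, and $n\le N$. For (2), take $n$ between $N$ and $N+d$. The second inequality forces $U=0$, so the spaces $E_{y_0},\dots,E_{y_n}$ are in direct sum. $\square$

**Proposition 3.2.** *There is an integer $N_0=N_0(g,p)$ with the following property. Let $g\geq2$, let $W\subset V$ be a subspace, and let $\sigma\in(0,1]$ be a rational number with denominator at most $g$. Assume that*

- *$d-t(U)\geq\sigma\dim(V/U)$ for all $U\subset V$;*
- *$t(U)<\sigma\dim U$ for all $0\ne U\subset W$.*

*Then there are integers $0<M<N\le N_0$ and a matrix $u\in\mathrm{SL}_N(\mathbb Z)$ such that, for general $x\in S^N$:*

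1. *the first $M+1$ rows of $u$ give a surjection $\bigoplus_iT_{x_i}\to V^{M+1}$;*
2. *the first $M$ rows of $u$ give an injection $\bigoplus_i(T_{x_i}\cap W)\to W^M$.*

*Proof.* Shrink $S$ so that the spaces $T_x\cap W$ form a subbundle. Both conditions are then open in $x$. Comparing denominators, we have $t(U)\le(\sigma-g^{-2})\dim U$ for $U\subset W$. Put
$$M_1=(2g+3)g^2,\qquad N_1=\lceil(M_1+1)/\sigma\rceil+g+1 .$$
Then
$$(N_1+g)(\sigma-g^{-2})\le(M_1+1)(1-g^{-2})+2g+2<M_1 .$$
By Lemma 3.1, there are $x\in S^{N_1}$ and an $(M_1+1)\times N_1$ matrix over $\overline K$ for which (1) and (2) hold. Fix this $x$. A product of two minors gives a non-zero polynomial $\Pi$ in the matrix entries, of degree at most $2gN_1$, whose non-vanishing implies both conditions.

We now descend to $\mathbb F_p$. Choose $s$ with $p^s>2gN_1s$. The polynomial $\Pi$ vanishes on a proportion at most $2gN_1/p^s$ of the matrices over $\mathbb F_{p^s}$. So there is such a matrix none of whose $s$ Galois conjugates is a zero of $\Pi$.

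Replace each of its entries by the $s\times s$ matrix over $\mathbb F_p$ of multiplication by that entry, and repeat each point $x_i$ exactly $s$ times. Over $\overline K$, the resulting linear maps are the direct sums of the maps given by the conjugates. Hence (1) and (2) hold for a matrix over $\mathbb F_p$, with $M=sM_1$ and $N=sN_1$.

Its first $M+1$ rows are independent by (1), and $M+1<N$. Complete these rows to an element of $\mathrm{SL}_N(\mathbb F_p)$ and lift it to $\mathrm{SL}_N(\mathbb Z)$. $\square$

## 4. A height inequality

### 4.1. Equations of small height

**Lemma 4.1.** *In the setting of Lemma 2.6, assume that $L$ is even. Let $\Sigma\subset Y(\overline K)$ be an $L^{m_0}$-dense set on which $\widehat h_L\le\mu$. Then for every $\epsilon>0$ there are $f_1,\dots,f_r\in I$ that form a basis of $\mathfrak m/\mathfrak m^2$ and satisfy*
$$H(f_i)\le12h(A)+2m_0\mu+5\epsilon .$$

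*Proof.* Take a basis $s_1,\dots,s_D$ of $H^0(A,L^{m_0})$ as in Proposition 2.3, and put $\beta=4h(A)+\epsilon$. Fix a place $v_0$. A real divisor of positive degree on a curve is $\mathbb Q$-linearly equivalent to an effective one. So we may rescale each $s_a$ by an element of $\overline K^\times$ in such a way that $\log\|s_a\|_{v,\sup}$ is at most $\beta$ at $v_0$ and at most $0$ elsewhere. Then
$$\sum_v\log\max_a\|s_a\|_{v,\sup}\le\beta .$$

Choose $x_1,\dots,x_\nu\in\Sigma$ such that $I$ is the space of sections vanishing at these points. Each projective point $(s_1(x_i):\dots:s_D(x_i))$ has Weil height at most $b:=\beta+m_0\mu$.

Let $K'$ be a field of definition of these data, with degree $\kappa=[K':K]$ and genus $\gamma$. Replacing $K'$ by $K'^{1/p^i}$ multiplies $\kappa$ by $p^i$ and preserves $\gamma$. So we may assume that $D\gamma/\kappa<\epsilon/2$ and $1/\kappa<\epsilon$.

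On the curve of $K'$, let $\mathcal E\subset\mathcal O^D$ be the subbundle with generic fiber $I$. The quotient embeds in a sum of $\nu$ line bundles of degree at most $\kappa b$, so $\deg\mathcal E\geq-\kappa\nu b$. Take a line bundle $\mathcal L$ of degree $t=\lceil\kappa(2b+\epsilon)\rceil$. Let $I'\subset I$ be the subspace spanned by the global sections of $\mathcal E\otimes\mathcal L$.

The subsheaf generated by these sections embeds in $\mathcal L^{\oplus\dim I'}$ by a coordinate projection. Riemann–Roch therefore gives
$$(t+1-\gamma)\dim I-\kappa\nu b\le h^0(\mathcal E\otimes\mathcal L)\le(t+1)\dim I' .$$
Hence
$$\dim(I/I')\le\frac{\nu b+D\gamma/\kappa}{2b+\epsilon}<\frac\nu2 .$$
By Lemma 2.6, $I'$ spans $\mathfrak m/\mathfrak m^2$. Finally, a non-zero section of $\mathcal E\otimes\mathcal L$ gives an element $f\in I$ with $H(f)\le\beta+t/\kappa\le\beta+2b+2\epsilon$. This is the required bound. $\square$

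### 4.2. Maps to abelian varieties

**Proposition 4.2.** *For each $n$ there are constants $m_1(n)$ and $C(n)$ with the following property. Let $\dim A\le n$, and let $Y\subsetneq A$ be cut out by an even very ample $L$. Let $\varphi$ be a morphism from the smooth locus $Y^{\rm sm}$ to an abelian variety $A'$. Let $\Sigma\subset Y(\overline K)$ be an $L^{m_1}$-dense set on which $\widehat h_L\le\mu$, and assume that $d\varphi$ is surjective at every point of $\Sigma\cap Y^{\rm sm}$. Then*
$$h(A')\le C(n)\,\bigl(h(A)+\mu\bigr).$$

*Proof.* Put $m_1=2nm_0$, and take $f_1,\dots,f_r$ as in Lemma 4.1. By Remark 2.7 there is a point $x\in\Sigma$ at which the $df_i$ are independent. Then $x\in Y^{\rm sm}$. Put $T=T_xY$ and
$$\rho_v=\frac{\|df_1\wedge\dots\wedge df_r(x)\|_v}{\prod_i\|f_i\|_{v,\sup}}\le1 .$$

**Claim.** *The $v$-adic operator norm of $d\varphi:T\to\operatorname{Lie}A'$ is at most $\rho_v^{-1}$.*

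Expand the $f_i$ on $x+A^+$ in a frame of constant norm. Scale them to power series with integral coefficients. Since $|\mathbb C_v^\times|$ is dense, we can do this so that the norm $\rho$ of the wedge of their linear parts is as close to $\rho_v$ as we wish.

After an integral linear change of coordinates, the coordinates are $(z,w)$ with $T=\{w=0\}$, and
$$(f_1,\dots,f_r)=Jw+Q(z,w).$$
Here $J$ is an integral matrix with $|\det J|=\rho$, and $Q$ has order at least $2$. Put $\varpi=\det J$. Since $\varpi J^{-1}$ is integral,
$$\varpi^{-1}J^{-1}f(\varpi z,\varpi w)=w+Q_1(z,w),$$
where $Q_1$ has integral coefficients and order at least $2$.

The equation $w+Q_1(z,w)=0$ has a power series solution $w(z)$ with integral coefficients and order at least $2$. It converges for $\|z\|<1$, and $1+\partial Q_1/\partial w$ is invertible along its graph. We obtain an analytic map from the open polydisc of radius $\rho$ in $T\otimes\mathbb C_v$ to $A^{\rm an}$. It sends $0$ to $x$, and its differential at $0$ is the inclusion of $T$.

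The image of this map lies in the locus where the $f_i$ vanish and the $df_i$ are independent. That locus is smooth, and its connected component through $x$ is open in $Y^{\rm sm}$. So we may compose with $\varphi$. Lemma 2.1, applied to the lines through $0$, bounds the norm of $d\varphi$ by $\rho^{-1}$. This proves the claim.

The element $df_1\wedge\dots\wedge df_r(x)$ generates $\det(\operatorname{Lie}A/T)^\vee\otimes L^{rm_0}|_x$. This line has degree $h(A)+\deg T+rm_0\widehat h_L(x)$. Hence
$$R:=-\sum_v\log\rho_v=B+\deg T,\qquad\text{where }B=\sum_iH(f_i)+rm_0\widehat h_L(x)+h(A).$$

We may assume $g'=\dim A'\geq1$; note that $g'\le n$. Let $T_0$ be the kernel of $d\varphi$. The isomorphism $\det(T/T_0)\to\det\operatorname{Lie}A'$ has $v$-adic norm at most $\rho_v^{-g'}$. Therefore
$$h(A')\le g'R-\deg T+\deg T_0=g'B+(g'-1)\deg T+\deg T_0 .$$
Lemma 4.1 bounds $B$, and Corollary 2.4 bounds $\deg T$ and $\deg T_0$ from above. Letting $\epsilon\to0$ gives the proposition. $\square$

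**Corollary 4.3.** *If $A'\subset A$ is an abelian subvariety and $\dim A\le n$, then $h(A')\le\max\{1,C(n)\}\,h(A)$.*

*Proof.* If $A'\ne A$, take $Y=A'$, any even very ample $L$ that cuts it out, the identity for $\varphi$, and the torsion points of $A'$ for $\Sigma$. $\square$

## 5. Non-density of small points

### 5.1. Tangent subgroups

Fix a subvariety $X\subset A$ of dimension $d$ and a number $\sigma\in(0,1)$. For a $p$-subgroup $G$, put
$$\Phi_X(G)=\log_pe_X(G)-\sigma\log_p|G| .$$
Call $G$ *$\sigma$-tangent* if $\Phi_X(G')\le\Phi_X(G)$ for all $G'\subset G$. For $\sigma=\sigma(X)$ this is the notion of §1.2. For $G'\subset G$ we have
$$\Phi_X(G)=\Phi_X(G')+\Phi_{X/G'}(G/G'). \tag{5.1}$$
We also have
$$\Phi_X(G_1)+\Phi_X(G_2)\le\Phi_X(G_1\cap G_2)+\Phi_X(G_1+G_2). \tag{5.2}$$
Indeed, $A/(G_1\cap G_2)$ embeds in $A/G_1\times A/G_2$. So the function field of $X/(G_1\cap G_2)$ is the compositum of the function fields $K_i$ of $X/G_i$. Both $K_i$ contain the function field $K_+$ of $X/(G_1+G_2)$, and $[K_1K_2:K_1]\le[K_2:K_+]$.

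The subgroup schemes of $A[F]$ correspond to the *$p$-closed* subspaces of $\operatorname{Lie}A$, that is, those stable under $w\mapsto w^{[p]}$. If $G_U$ corresponds to $U$, then
$$\Phi_X(G_U)=t_X(U)-\sigma\dim U. \tag{5.3}$$
To see this, note that $\overline K(X/G_U)$ contains all $p$-th powers in $\overline K(X)$. The derivations of $\overline K(X)$ over it are the generic tangent vectors of $X$ that lie in $U\otimes\overline K(X)$.

**Lemma 5.1.** *Let $W\subset\operatorname{Lie}A$ be $p$-closed. Among the subspaces of $W$ that maximize $t_X(U)-\sigma\dim U$, let $U$ have the largest dimension. Then $U$ is $p$-closed.*

*Proof.* Put $U'=U+U^{[p]}\subset W$. Let $U_0$ be the kernel of the surjective $p$-linear map $U\to U'/U$, $w\mapsto w^{[p]}$. Then $\dim(U'/U)=\dim(U/U_0)$.

Let $\xi=\sum a_iw_i$ be a generic tangent vector of $X$, with $w_i\in U$ and $a_i\in\overline K(X)$. The derivation $\xi^p$ is again tangent to $X$. Since the $w_i$ commute, the formulas of Jacobson and Hochschild give
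$$\xi^p\equiv\sum a_i^pw_i^{[p]}\pmod{U\otimes\overline K(X)} .$$
As $\xi$ varies, these classes span a subspace of $(U'/U)\otimes\overline K(X)$ of dimension $t_X(U)-t_X(U_0)$. Using the maximality of $U$, we get
$$t_X(U')-t_X(U)\geq t_X(U)-t_X(U_0)\geq\sigma\dim(U/U_0)=\sigma\dim(U'/U).$$
So $U'$ is also a maximizer, and hence $U'=U$. $\square$

**Lemma 5.2.**

1. *We have $\sigma(X)\geq\sigma$ if and only if $A[F]$ is $\sigma$-tangent to $X$.*
2. *If $\sigma(X)\geq\sigma$ and $G$ is $\sigma$-tangent to $X$, then $\sigma(X/G)\geq\sigma$.*
3. *If no point of order $p$ stabilizes $X$, then every $\sigma$-tangent $G$ is connected.*

*Proof.* (1) The inequality $\sigma(X)\geq\sigma$ says that $\operatorname{Lie}A$ maximizes $t_X(U)-\sigma\dim U$. By Lemma 5.1 it suffices to test this on $p$-closed $U$. Now use (5.3).

(2) We first show that extensions of $\sigma$-tangent subgroups are $\sigma$-tangent. Suppose that $G_1$ is $\sigma$-tangent to $X$ and that $G_2/G_1$ is $\sigma$-tangent to $X/G_1$. For $G'\subset G_2$, (5.2) and (5.1) give
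$$\Phi_X(G')\le\Phi_X(G'+G_1)+\Phi_X(G'\cap G_1)-\Phi_X(G_1)\le\Phi_X(G'+G_1)\le\Phi_X(G_2).$$

Now let $G_2$ be the kernel of $A\to(A/G)^{(p)}$. It is an extension of $G^{(p)}$ by $A[F]$, so it is $\sigma$-tangent. By (5.1), the group $G_2/G=(A/G)[F]$ is $\sigma$-tangent to $X/G$. Apply (1).

(3) Let $G^0$ be the identity component. The map $X/G^0\to X/G$ is separable. It is generically injective, because no non-zero point of $G$ stabilizes $X$. So $e_X(G)=e_X(G^0)$, and $\Phi_X(G^0)\le\Phi_X(G)$ forces $G=G^0$. $\square$

### 5.2. Proof of Theorem 1.4

The translate $X-P$ has the same tangent subgroups as $X$. It is cut out by $T_P^*L$, and hence by $L^3\cong T_P^*L\otimes(T_{-P}^*L\otimes L)$. After changing the constants by a factor $3$, we may therefore assume that $P=0$ and that $L$ is very ample. We may also assume $h(A)>0$.

Take $N_0$ from Proposition 3.2. Take $m_0$, $m_1$ and $C$ from Lemma 2.6 and Proposition 4.2, for dimension at most $gN_0$. Fix a power $q=p^n>4N_0C$, and put
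$$a=q^{2gN_0}+2,\qquad c=\frac1{aq^2},\qquad m=(2m_0g^2+m_1)\,aq^2 .$$
These numbers depend only on $g$ and $p$. Let
$$\Sigma=\{x\in X(\overline K)\mid\widehat h_L(x)<c\,h(A)\}.$$
We assume that $\Sigma$ is $L^m$-dense and derive a contradiction. Throughout, $\sigma=\sigma(X)$.

*Step 1. We factor $[q]$ through an abelian variety of large height.*

Among the subgroup schemes $G$ with $A[F^n]\subset G\subset A[q]$ that maximize $\Phi_X$, choose one of largest order. Put $A_1=A/G$ and $X_1=X/G$. Let $\pi:A\to A_1$ and $\pi':A_1\to A$ be the isogenies with $\pi'\pi=[q]$.

The group $G/A[F^n]$ is tangent to $X^{(q)}$, so it equals $G_0^{(q)}$ for some $G_0$ tangent to $X$. By hypothesis,
$$h(A_1)=q\,h(A/G_0)\geq\tfrac q2\,h(A). \tag{5.4}$$
By Lemma 5.2(2), $\sigma(X_1)\geq\sigma$.

By the choice of $G$, every non-trivial subgroup scheme of $\ker\pi'$ has $\Phi_{X_1}<0$. In particular, no non-zero point of $\ker\pi'$ stabilizes $X_1$. Moreover, for $W=\ker d\pi'$, Lemma 5.1 and (5.3) give
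$$t_{X_1}(U)<\sigma\dim U\qquad\text{for all }0\ne U\subset W .$$
So Proposition 3.2 applies to the tangent spaces of $X_1$. It gives $M<N\le N_0$ and $u\in\mathrm{SL}_N(\mathbb Z)$. Let $\Omega\subset(X_1^{\rm sm})^N$ be the dense open set on which condition (1) of that proposition holds.

*Step 2. We construct a subvariety of $A^N$ that maps separably to $A_1$.*

Put $B=A^M\times A_1^{N-M}$ and consider the isogenies
$$\alpha=(1,\pi):A^N\to B,\qquad\beta=(1,\pi'):B\to A^N,\qquad\rho=(\pi,1):B\to A_1^N .$$
The matrix $u$ acts as an automorphism of $A^N$ and of $A_1^N$. Put
$$\psi=\beta\alpha u,\qquad Z=\alpha u(X^N),\qquad Y=\beta(Z)=\psi(X^N).$$
Since $\rho(Z)=u(X_1^N)$, the variety $Z$ is an irreducible component of the scheme
$$Z'=\rho^{-1}\bigl(u(X_1^N)\bigr)=u(X_1^N)\times_{A_1^M}A^M .$$

Let $x\in X^N$ satisfy $\pi(x)\in\Omega$, and put $z=\alpha u(x)$. The projection $u(X_1^N)\to A_1^{M+1}$ is smooth at $\rho(z)$. By base change, $Z'\to A^M\times A_1$ is smooth at $z$. Hence $Z=Z'$ near $z$, and the projection $\operatorname{pr}_{M+1}:Z\to A_1$ is smooth at $z$.

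We claim that $\beta:Z\to Y$ is birational. A tangent vector to $Z$ at $z$ that is killed by $d\beta$ has the form $(0,w)$ with $w\in W^{N-M}$. Applying $d\rho$ and $u^{-1}$ to it, we obtain an element of $\bigoplus_i(T_{\pi(x_i)}X_1\cap W)$ that is killed by the first $M$ rows of $u$. For general $x$ this element is zero by Proposition 3.2(2), so $w=0$. Thus $\beta|_Z$ is separable.

If $\beta|_Z$ were not generically injective, then $Z$ would be stabilized by a point $(0,b)$ with $0\ne b\in(\ker\pi')^{N-M}$. Applying $\rho$ and $u^{-1}$, we would obtain a non-zero point of $(\ker\pi')^N$ that stabilizes $X_1^N$. Step 1 excludes this, and the claim follows.

Being finite and birational, $Z\to Y$ is an isomorphism over $Y^{\rm sm}$. We obtain a morphism
$$\varphi=\operatorname{pr}_{M+1}\circ\beta^{-1}:Y^{\rm sm}\to A_1 .$$
Its differential is surjective at every smooth point $\psi(x)$ with $\pi(x)\in\Omega$.

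*Step 3. We find enough small points on $Y$.*

By Lemma 2.5, the very ample bundle $L_1=\pi'^*L^a$ cuts out $X_1$. Put $r=g-d$. Lemma 2.6 and Remark 2.7 give a section $\Delta$ of $L_1^{2m_0r}$ and a frame of the tangent bundle of $X_1\setminus\operatorname{div}\Delta$ whose coordinates are sections of the same bundle.

Write the map of Proposition 3.2(1) in these frames, and take a maximal minor that is not identically zero. It involves at most $d$ columns from each factor. Multiplying it by suitable positive powers of the $\Delta(x_i)$, we obtain a section of $(L_1^{\boxtimes N})^{2m_0r(d+1)}$ that is not zero on $X_1^N$ and vanishes on $X_1^N\setminus\Omega$. Its pull-back $s$ to $A^N$ is a section of $(L^{\boxtimes N})^{b}$ with $b\le2m_0g^2aq^2$.

The kernel of $\psi$ is killed by $q$, so there is an isogeny $\psi'$ with $\psi'\psi=[q]$. By Lemma 2.5, the even very ample bundle $\mathcal M=\psi'^*(L^{\boxtimes N})^a$ cuts out $Y$. It satisfies $\psi^*\mathcal M\cong(L^{\boxtimes N})^{aq^2}$. Put
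$$\Sigma'=\psi\bigl(\Sigma^N\setminus\operatorname{div}(s)\bigr).$$
By §2.1 and the choice of $m$, the set $\Sigma'$ is $\mathcal M^{m_1}$-dense in $Y$. On it we have $\widehat h_{\mathcal M}\le Naq^2c\,h(A)=N\,h(A)$. By Step 2, $d\varphi$ is surjective on $\Sigma'\cap Y^{\rm sm}$.

Proposition 4.2 and (5.4) now give
$$\tfrac q2\,h(A)\le h(A_1)\le C\bigl(h(A^N)+N\,h(A)\bigr)\le2N_0C\,h(A).$$
This contradicts the choice of $q$, and the theorem is proved. $\square$

## 6. Consequences of the main result

### 6.1. Stable subvarieties and ordinary abelian varieties

*Proof of Theorem 1.1.* In both cases $X$ is spanning. By Theorem 1.4, it suffices to show that $h(A/G)\geq h(A)$ for every tangent $G$. Such a $G$ is connected by Lemma 5.2(3).

Suppose that $A$ is ordinary. Then $G$ is of multiplicative type, so the dual isogeny $(A/G)^\vee\to A^\vee$ is étale. It induces a non-zero map of Hodge line bundles. Hence $h(A/G)=h((A/G)^\vee)\geq h(A^\vee)=h(A)$.

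Suppose that $X$ is stable, so that $\sigma(X)=d/g$. Put $G_i=G\cap A[F^i]$, and let $H_i\cong G_{i+1}/G_i$ be the image of $G_{i+1}$ in $A^{(p^i)}[F]$. By (5.1), (5.2) and (5.3),
$$\Phi_X(G_{i+1})-\Phi_X(G_i)\le\Phi_{X^{(p^i)}}(H_i)\le0 .$$
By stability, the last inequality is strict unless $H_i$ is trivial or equal to $A^{(p^i)}[F]$. Since $\Phi_X(G)\geq0$, one of these two cases occurs for each $i$. So $G=A[F^n]$ for some $n$, and $h(A/G)=p^nh(A)$. $\square$

*Proof of Corollary 1.2.* A spanning curve has $t_X(U)=0$ for every proper subspace $U$, so it is stable. Apply Theorem 1.1 to $L^\delta$. The resulting divisor meets $X$ in at most $m\delta\deg_LX$ points. $\square$

### 6.2. Subvarieties of simple abelian varieties

In this subsection $A$ is simple, and degrees refer to a fixed polarization. We use the following theorem, which Debarre and Moonen proved in every characteristic.

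**Theorem 6.1** ([DM]). *Let $Y,Z$ be subvarieties of a simple abelian variety of dimension $g$. If $\dim Y+\dim Z\le g$, then $\dim(Y+Z)=\dim Y+\dim Z$. If $\dim Y+\dim Z\geq g$, then $Y\cap Z\ne\emptyset$.*

**Lemma 6.2.** *Let $Y\subset A$ be a subvariety of dimension $i<g$. Then $e_Y(G)\le C_Y|G|^{i/g}$ for all $p$-subgroups $G$, where $C_Y$ is bounded in terms of $A$ and $\deg Y$.*

*Proof.* We may assume $i\geq1$. Put $n_l=\lceil lg/i\rceil$ and $x_0=0$. Define $\lambda:A^g\to A^i$ by
$$\lambda(x)_l=\sum_{n_{l-1}\le a\le n_l}x_a .$$

We show that $\lambda(Y^g)=A^i$. Given $(b_1,\dots,b_i)$, we construct subvarieties $Z_l$ of dimension $n_li-lg$, starting with $Z_0=\{0\}$. Each point of $Z_l$ will be the coordinate $x_{n_l}$ of a solution of the first $l$ equations $\lambda(x)_1=b_1,\dots,\lambda(x)_l=b_l$.

Let $Z$ be the sum of $Z_l$ and $n_{l+1}-n_l-1$ copies of $Y$. By Theorem 6.1 it has dimension $(n_{l+1}-1)i-lg<g$, and $Y\cap(b_{l+1}-Z)$ is non-empty. This intersection has dimension at least $n_{l+1}i-(l+1)g$, so it contains a suitable $Z_{l+1}$.

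Thus $Y^g\to A^i$ is surjective and generically finite. Its degree $D(Y)$ is bounded in terms of $A$ and $\deg Y$. The same construction applies to $Y/G$, and
$$D(Y)\,|G|^i=e_Y(G)^g\,D(Y/G)\geq e_Y(G)^g .\qquad\square$$

*Proof of Theorem 1.3.* We use $\Phi_X$ with $\sigma=d/g$.

*Step 1. We minimize the normalized degree.* The values of $\Phi_X$ lie in $\frac1g\mathbb Z$, and they are bounded above by Lemma 6.2. Dividing by a maximizer, we may assume that $\Phi_X\le0$.

Since $\Phi_X(A[F])=0$, Lemma 5.2(1) gives $\sigma(X)=d/g$. Equivalently, $t_X(U)\le\frac dg\dim U$ for all $U$. The tangent subgroups are then the elements of
$$\mathcal T=\{G\mid\Phi_X(G)=0\}.$$
No point of order $p$ stabilizes $X$, so these subgroups are connected. By (5.2), $\mathcal T$ is closed under intersection. For $G\in\mathcal T$, all of this also applies to $X/G$, whose tangent subgroups are the quotients $G'/G$ with $G\subset G'\in\mathcal T$.

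*Step 2. The elements of $\mathcal T$ that do not contain $A[F]$ have bounded order.* The argument is modelled on the fact, familiar from Ax's work [Ax], that the transverse part of a Gauss map is constant along the leaves of a linear foliation.

Let $G$ be such an element and $\pi:A\to A/G$ the quotient map. Put $W=\operatorname{Lie}G$ and $V'=d\pi(\operatorname{Lie}A)\ne0$. Since $G\cap A[F]\in\mathcal T$, we have $t_X(W)=\frac dg\dim W$. So the image under $d\pi$ of the generic tangent space of $X$ has dimension $\frac dg\dim V'$.

This image lies in the intersection of $V'$ with the generic tangent space of $X/G$. That intersection has dimension at most $\frac dg\dim V'$, so the two spaces agree. Hence the image is defined over $\overline K(X/G)$. It is not defined over $\overline K$, since $t_{X/G}(U)<\dim U$ for $U\ne0$. So some ratio $f$ of its Plücker coordinates is a non-constant element of $\overline K(X/G)$.

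In a basis of $\operatorname{Lie}A$ adapted to $W$, the function $f$ is also a ratio of Plücker coordinates of the tangent space of $X$. Thus for every constant $b$, the function $f-b$ is a ratio of two elements of a fixed finite-dimensional space of functions on $X$. The degree of its divisor of zeros on $X^{\rm sm}$ is therefore bounded independently of $G$ and $b$.

Choose $b$ so that $f-b$ vanishes along a prime divisor $Y$ that meets $X^{\rm sm}$. Then both $\deg Y$ and $\operatorname{ord}_Y(f-b)$ are bounded. The extension $\overline K(X)/\overline K(X/G)$ is purely inseparable, so its degree is the product of the ramification index and the residue degree at $Y$. These are at most $\operatorname{ord}_Y(f-b)$ and $e_Y(G)$ respectively. Lemma 6.2 gives
$$|G|^{d/g}=e_X(G)\le C'|G|^{(d-1)/g}$$
with $C'$ independent of $G$. So $|G|$ is bounded.

*Step 3. We nearly minimize the Faltings height.* Put $h_0=\inf_{G\in\mathcal T}h(A/G)$. It suffices to find $G\in\mathcal T$ with $h(A/G)\le2h_0$, because Theorem 1.4 then applies to $X/G$. If $h_0>0$ this is clear, so assume $h_0=0$.

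If $G\in\mathcal T$ contains $A[F]$, then $A/G=(A/G')^{(p)}$ for some $G'\in\mathcal T$ of smaller order. By Step 2, there is therefore a sequence $G_i\in\mathcal T$ of bounded order with $h(A/G_i)\to0$. Put $G'_n=\bigcap_{i\geq n}G_i\in\mathcal T$. This group is the intersection of a bounded number of the $G_i$ with $i\geq n$, so $A/G'_n$ embeds in the product of the corresponding quotients $A/G_i$.

Corollary 4.3 gives $h(A/G'_n)\to0$. The groups $G'_n$ increase and have bounded order, so they are eventually constant. Hence $h(A/G'_n)=0$ for large $n$, which completes the proof. $\square$

### 6.3. Optimality

**The degree.** Let $X$ be as in Theorem 1.1 and cut out by $L$. For $n$ prime to $p$, let $X_n$ be a component of $[n]^{-1}X$. It has the same tangent spaces as $X$, and it is not stabilized by a point of order $p$. It is cut out by $L^{n^2}$, and $\mu_L(X_n)=\mu_L(X)/n^2$. So the factor $1/\delta$ in (1.1) cannot be improved, in any dimension.

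**The Faltings height.** Let $A$ be the Jacobian of a non-isotrivial curve of genus $g\geq2$, let $X$ be a symmetric theta divisor, and let $L=\mathcal O(X)$. Then $X$ satisfies the hypotheses of Theorem 1.1. Zhang's inequality [Gu1, §4] bounds $\mu_L(X)$ by $g$ times the normalized height of $X$. By the formula recalled after Theorem 2.2,
$$\mu_L(X)\le\tfrac12h(A).$$
So (1.1) is sharp up to the value of $c$.

**The hypothesis of Theorem 1.4.** In the previous example, suppose that $A$ is ordinary. For $q=p^n$, the Verschiebung $V:A^{(q)}\to A$ is étale. A component $X'$ of $V^{-1}X$ is stable and is cut out by $V^*L$. However,
$$\mu_{V^*L}(X')=\mu_L(X)\le\frac{h(A^{(q)})}{2q}.$$
So (1.1) fails for $X'$ when $q$ is large, and the condition on tangent subgroups cannot be omitted.
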